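\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[A sublogarithmic weak type bound]{A sublogarithmic weak type $(1,1)$ bound for the maximal operator on Euclidean balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centered Hardy--Littlewood maximal operator $M$ on Euclidean balls in $\R^d$ satisfies
$$
|\{Mf>\lambda\}|\le C(\log d)^{11/12}\lambda^{-1}\|f\|_{L_1},\qquad d\ge2,
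$$
with an absolute constant $C$. Hence the weak type constant for balls, unlike that for cubes, grows more slowly than every power of $d$. To compare ball averages with the heat flow, we translate the data by independent subordinate Brownian motions and prove an energy estimate for the Darboux equation. The gain over $\log d$ comes from the Pr\'ekopa--Leindler inequality. As applications, we obtain the same bound for the semigroups of all subordinate Brownian motions, and $L_p$-bounds for $p$ near $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Averaging a function over a ball and running a diffusion are closely related operations. If $W$ is the Brownian motion generated by $\Delta$, then $P_sf(x)=\E f(x+W_s)$ solves the heat equation. In high dimension $|W_s|$ is close to $\sqrt{2ds}$, so $P_sf$ resembles the mean of $f$ over a ball of that radius. This resemblance is a basic tool in the study of
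$$
Mf(x):=\sup_{r>0}\frac1{|B_r|}\int_{B_r(x)}|f(y)|\dd y .
$$
Let $\cC_d$ be the least constant such that $|\{Mf>\lambda\}|\le\cC_d\lambda^{-1}\|f\|_{L_1}$ for all $f$ and all $\lambda>0$. Stein and Str\"omberg \cite{SS} proved $\cC_d\le Cd$, and the true order of growth of $\cC_d$ has been an open problem since their work.

There are two ways to see why the comparison with the heat flow is delicate. In probabilistic terms, the length of a Gaussian vector has relative fluctuations of order $d^{-1/2}$. For a uniform point of a ball they are of order $d^{-1}$. A pointwise domination of a ball by a Gaussian therefore costs a factor $\sqrt d$. In analytic terms, ball averages do not form a semigroup. With $N=d+2$, the mean $u(t,x)$ of $f$ over $B_{\sqrt{2Nt}}(x)$ solves the Darboux equation
\begin{equation}\label{epd}
\partial_tu+\frac{2t}N\partial_t^2u=\Delta u .
\end{equation}
This equation is hyperbolic, and its solutions have sharp fronts.

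In this paper we prove
\begin{equation}\label{intro}
\cC_d\le C(\log d)^{11/12}.
\end{equation}

Our smoothing of the data adapts a device of Choi, Kang and Park \cite{CKP}. They realize part of an operator by an independent additive process and let this process act on the data as a random translation. Such a translation commutes with the equation and increases no Lebesgue norm, so estimates pass through it with unchanged constants. An earlier form of the device is due to Krylov and Priola \cite{KP}. We use random translations in three ways.

First, we translate the data by a small subordinate Brownian motion. This preserves \eqref{epd} exactly and makes its fronts so gentle that the hyperbolic term can be absorbed in an energy estimate. Second, the translations used at different scales differ by independent increments, so the energies of different scales telescope (Theorem \ref{energy}). Third, an additional Brownian translation turns ball averages, over short time intervals, into an exact heat flow.

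The first two steps and a chaining over $\log d$ time scales give $\cC_d\le C\log d$. To go further we use that positive heat flows are almost log-convex in space. Because of this, oscillations created at different times cannot cancel when they are added up. The Pr\'ekopa--Leindler inequality then shows that most time scales contribute very little (Theorem \ref{heat}).

We now review earlier work. For $p>1$ the $L_p$-norm of $M$ is bounded independently of $d$ \cite{St82,SS}. The weak type constant for $d=1$ was found by Melas \cite{Me}. For arbitrary symmetric convex bodies the weak type constant is $O(d\log d)$ \cite{SS}. Naor and Tao \cite{NT} extended this to Ahlfors--David regular spaces, showed that it is sharp there, and proved a localization theorem which we use. For lacunary radii the bound $O(\log d)$ is due to Men\'arguez and Soria \cite{MS}. For cubes, Aldaz \cite{Al} proved that the constants are unbounded, and Iakovlev and Str\"omberg \cite{IS} proved that they are at least $cd^{1/4}$. The best bounds known to us for balls and for the heat maximal operator are $O(\sqrt d\log d)$ and $O(\log d)$, respectively. Both were announced in 2026 by Spector and Stockdale \cite{SpS}. We quote that preprint from memory, and nothing below depends on it. Estimate \eqref{intro} improves both bounds and the lacunary one.

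Some of our tools have well-known precedents. Truncated energy estimates for $L_1$ data go back to Boccardo and Gallou\"et \cite{BG}. Eldan and Lee \cite{EL} used the log-convexity of heat flows to improve Markov's inequality at a fixed time. Our use of the Pr\'ekopa--Leindler inequality follows Maurey \cite{Ma}, and Step 3 in Section \ref{secheat} is a weak form of the small deviation inequality of Paouris and Valettas \cite{PV}. The examples of Ornstein \cite{Or} and Tao \cite{Ta} show that reversibility and the Markov property alone give no weak type maximal inequality.

This paper does not decide whether $\sup_d\cC_d$ is finite. It rules out polynomial growth and logarithmic growth. We do not expect the exponent $11/12$ to be optimal.

We end the introduction with notation. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. We write $\|\cdot\|_p$ for the norm of $L_p(\R^d)$, $|E|$ for Lebesgue measure, and $r_+=\max(r,0)$. A \emph{dyadic number} is an integer power of $2$. A \emph{dyadic interval} is an interval $[i\tau,(i+1)\tau)$ with $i\in\mathbb Z$ and $\tau$ dyadic. If $u$ depends on time and $I$ is an interval, then $u_I$ is the mean of $u$ over $I$.

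\section{Settings and Main results}

\subsection{Settings}

$\bullet$ \textbf{Averages.} Put $N:=d+2$. Let $A_t$ be the averaging operator over balls of radius $\sqrt{2Nt}$, so that $Mf=\sup_tA_t|f|$. We write
$$
P_s:=e^{s\Delta},\qquad \bar P_a:=\frac1a\int_0^aP_s\dd s,\qquad \cM f:=\sup_{a>0}\bar P_a|f| .
$$

$\bullet$ \textbf{Random translations.} The uniform law on a ball of $\R^d$ is the projection of the uniform law on the sphere of $\R^N$ with the same radius. Thus \eqref{epd} is the Darboux equation for spherical means in $\R^N$. Adding an independent Gaussian vector in $\R^N$ and using rotation invariance, we get
\begin{equation}\label{bessel}
P_sA_t=\E\,A_{Z(t,s)},\qquad Z(t,s):=t+2\sqrt{ts/N}\,Y_1+s|Y|^2/N,
\end{equation}
where $Y$ is a standard Gaussian vector in $\R^N$.

Let $\mathbf e$ be an independent exponential variable of mean one, and put
$$
R_hf(x):=\E f(x+W_{h\mathbf e})=(1-h\Delta)^{-1}f(x).
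$$
This is translation by the subordinate Brownian motion with Bernstein function $\log(1+h\lambda)$, taken at time one. For $h<h'$,
\begin{equation}\label{incr}
R_{h'}=R_h\Big(\frac h{h'}I+\Big(1-\frac h{h'}\Big)R_{h'}\Big),
\end{equation}
and the last factor is again a random translation.

$\bullet$ \textbf{Truncations.} For $u>0$ put
$$
\omega(u):=(1+u)^{-3/2},\qquad \Phi(u):=\frac{(u-1)_+^2}{u},\qquad \cI(u):=\int_{\R^d}\omega(u)|\nabla u|^2\dd x .
$$
The function $\Phi$ is convex and of class $C^{1,1}$, and $0\le\Phi'\le1$. The function $v:=u-\Phi(u)$ satisfies $0\le v\le u$, with $v=u$ where $u\le1$. Moreover,
\begin{equation}\label{trunc}
|\nabla v|^2+\Phi''(u)|\nabla u|^2\le C\omega(u)|\nabla u|^2 .
\end{equation}
For $L\ge0$ we have $\sum_{\tau\text{ dyadic}}\tau^{-1}(1-e^{-\tau|\xi|^2})^2e^{-2L\tau|\xi|^2}\le C|\xi|^2/(1+L)$. Hence Plancherel's theorem gives
\begin{equation}\label{planch}
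\sum_{\tau\text{ dyadic}}\frac1\tau\|(I-P_\tau)P_{L\tau}v\|_2^2\le\frac{C}{1+L}\,\cI(u).
\end{equation}

$\bullet$ \textbf{Quoted results.} We use the following four theorems.
\begin{enumerate}
\item[(Q1)] (Hopf--Dunford--Schwartz, \cite[Section VIII.7]{DS}.) $|\{\cM f>\lambda\}|\le C\lambda^{-1}\|f\|_1$.
\item[(Q2)] (Stein, \cite[Chapter III]{St70}.) $\|\sup_sP_s|f|\|_2\le C\|f\|_2$.
\item[(Q3)] (Naor--Tao, \cite{NT}.) Let $\cC_d'$ be the weak type $(1,1)$ constant of $M'f:=\sup_{1\le t\le d^2}A_t|f|$. Then $\cC_d\le C_0\cC_d'$ for $d\ge2$, with $C_0$ absolute. This is their localization to radii in $[r,dr]$, combined with scaling. It applies because $|B_{(1+1/d)r}|\le e|B_r|$.
\item[(Q4)] (Pr\'ekopa--Leindler, see \cite{Ga}.) Let $0<\alpha<1$, and let $h_0,h_1,h_2\ge0$ be integrable. If $h_0(\alpha x_1+(1-\alpha)x_2)\ge h_1(x_1)^\alpha h_2(x_2)^{1-\alpha}$ for all $x_1,x_2$, then $\int h_0\ge(\int h_1)^\alpha(\int h_2)^{1-\alpha}$.
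\end{enumerate}

\subsection{Main results}

The following is our main theorem.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $d\ge2$, $f\in L_1(\R^d)$ and $\lambda>0$,
$$
|\{Mf>\lambda\}|\le C(\log d)^{11/12}\lambda^{-1}\|f\|_1 .
$$
\end{theorem}

Since $\cC_d\le3^d$, we may assume that $d$ exceeds any given absolute constant. From now until Section \ref{secapp}, $f\in C_c^\infty(\R^d)$ is nonnegative and not identically zero. For $\theta>0$ we put
$$
h:=384\,\theta/N,\qquad u^\theta(t):=A_tR_hf .
$$
This is a positive Schwartz function of $x$, and it is smooth in $t\ge0$. The next lemma compares $u^\theta$ with the original averages and with the heat flow.

\begin{lemma}\label{compare}
Let $u=u^\theta$, and let $d$ be large.

$(i)$ $A_tf\le Cu(t)$ for $\theta\le t\le2\theta$.

$(ii)$ $\theta^{-1}\int_0^{3\theta}u(t)\dd t\le C\cM f$.

$(iii)$ Suppose that $Mf(x)\le1$. Then $P_su(t)(x)\le1$ for all $s,t\ge0$. Let $\tau\le s_*\le\theta$, and consider a segment of length $\tau$ in the $(t,s)$-rectangle $[\theta/2,3\theta]\times[\tau,s_*]$, parallel to one of the axes. The means of $P_su(t)(x)$ and of $u(t+s,x)$ over this segment differ by at most $C\tau^{-1}\sqrt{s_*\theta/N}$.
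\end{lemma}

\begin{proof}
$(i)$ By \eqref{bessel}, $u(t)=\E A_Zf$ with $Z=Z(t,h\mathbf e)$, and $\E|Z-t|\le Ct/N$. On the event $\{Y_1\ge0\}$ we have $Z\ge t$, so that
$$
A_Zf\ge(t/Z)^{d/2}A_tf\ge e^{-d(Z-t)/(2t)}A_tf .
$$
Now apply Jensen's inequality conditionally on this event.

$(ii)$ Put $\zeta=|Y|^2/N$. Then $\mathbb P(1/2\le\zeta\le2)\ge1/2$. By \eqref{bessel} with $t=0$,
$$
\frac14\int_0^{3\theta}u\dd t\le\E\Big[\frac1\zeta\int_0^{6\theta\zeta}u\dd t\Big]=\int_0^{6\theta}P_sR_hf\dd s\le(6\theta+h)\cM f .
$$

$(iii)$ By \eqref{bessel}, $P_su(t)$ is a mixture of ball averages of $f$. This proves the first claim. In particular $\varphi(t):=u(t,x)\in[0,1]$. Parametrize the segment by $\sigma\in[0,\tau]$, and write $Z(\sigma)$ for $Z(t,s)$ along it. Then
$$
\int_0^\tau\varphi(Z)\dd\sigma=\int_{Z(0)}^{Z(\tau)}\varphi(r)\dd r+\int_0^\tau\varphi(Z)(1-Z')\dd\sigma .
$$
Here $Z'$ is either $1+\sqrt{s/(Nt)}\,Y_1$ or $\sqrt{t/(Ns)}\,Y_1+\zeta$. In both cases $\E|Z-t-s|+\tau\E|Z'-1|\le C\sqrt{s_*\theta/N}$. Take expectations and use \eqref{bessel}.
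\end{proof}

Theorem \ref{main} rests on two estimates, which are proved in Section \ref{secproof}. The first is an energy estimate that is unaffected by a further Brownian translation.

\begin{theorem}\label{energy}
Let $d\ge6$ and $\sigma\ge0$. For each dyadic $\theta\in[1,d^2]$ put $u=P_{\sigma\theta}u^\theta$. Then
$$
\sum_\theta\int_{\theta/2}^{3\theta}\int_{\R^d}\omega(u)\Big(|\nabla u|^2+\frac{2t}N|\partial_tu|^2\Big)\dd x\dd t\le C\|f\|_1 .
$$
\end{theorem}

The second estimate concerns an exact heat flow that has already been running for a long time. For an integer $k$, let $H$ be the dyadic number in $[k^4,2k^4)$.

\begin{theorem}\label{heat}
There are absolute constants $k_0$ and $C_1$ with the following property. To each Borel set $\Omega\subset\R^d$ of finite measure there corresponds a set $\Omega^*\supset\Omega$ with $|\Omega^*|\le C_1|\Omega|$, for which the statement below holds.

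Let $k\ge k_0$, let $T$ be dyadic, and let $\cT$ be a set of at most $k$ dyadic numbers $\tau\le T/H$. Let $U(s)=P_{s+z}\phi$, where $z\ge HT$ and $\phi$ is a positive Schwartz function. Assume that $U(s)\le1$ on $\Omega^c$ for all $s\ge-T$. Put
$$
D_\tau:=\max_I\,(U_I-U_{I+\tau})_+,\qquad \delta:=\int_{-T}^\infty e^{2-s/T}\,\cI(U(s))\dd s,
$$
where $I$ runs over the dyadic intervals of length $\tau$ in $[0,2T]$. Then, for $k^{-1/2}\le\lambda\le1$,
$$
\Big|\Big\{x\notin\Omega^*:\sum_{\tau\in\cT}D_\tau(x)>\lambda\Big\}\Big|\le C\lambda^{-5}k^{9/10}\delta .
$$
\end{theorem}

\begin{remark}
Step 3 below can be applied to all scales at once. This gives $\cC_d\le C\log d$ without using $D_\tau$ or the bound in Theorem \ref{heat}. The point of that theorem is the exponent $9/10<1$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Put $k:=\lceil\log_2N\rceil+1$.

\textbf{Step 1.} Reduction.

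Let $\Omega:=\{Mf>1\}$ and $\lambda_0:=1/(2C_0C_1)$. By (Q3), $\lambda_0|\Omega^*|\le\frac12\cC_d'\|f\|_1$. We shall prove that
\begin{equation}\label{goal}
|\{M'f>\lambda_0\}\setminus\Omega^*|\le Ck^{9/10}(\log k)^6\|f\|_1 .
\end{equation}
The operator $M'$ is bounded on $L_1$. By homogeneity and density, \eqref{goal} therefore gives $\cC_d'\le\frac12\cC_d'+Ck^{11/12}$. Since $\cC_d'$ is finite, the theorem follows from (Q3).

\textbf{Step 2.} Chaining.

Let $x$ belong to the set in \eqref{goal}. By Lemma \ref{compare} $(i)$, there are a dyadic $\theta\in[1,d^2]$ and $t\in[\theta,2\theta)$ such that $u:=u^\theta$ satisfies $u(t,x)>\lambda_1$. Here $\lambda_1>0$ is absolute. Write $\nu(\tau):=N\tau/\theta$, and let $\tau_0$ be the dyadic number with $k^{1/2}\le\nu(\tau_0)<2k^{1/2}$.

Let $I_0\ni t$ be the dyadic interval of length $\tau_0$. Given $I_j$, let $I_{j+1}$ be the first dyadic interval of twice the length whose left endpoint is not smaller than that of $I_j$. We stop at the interval $I_*$ of length $\theta$. All these intervals lie in $[\theta,3\theta]$.

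If $|I_j|=\tau$, then $I_{j+1}$ is either $I_j\cup(I_j+\tau)$ or $(I_j+\tau)\cup(I_j+2\tau)$. Hence $u_{I_j}-u_{I_{j+1}}\le2\Lambda_\tau$ at $x$. Here $\Lambda_\tau$ is the maximum of $(u_J-u_{J+\tau})_+(x)$ over the dyadic intervals $J$ of length $\tau$ with $J\subset[t-\tau,t+3\tau]$ and $J\cup(J+\tau)\subset[\theta,3\theta]$. Thus
\begin{equation}\label{chain}
\lambda_1<|u(t,x)-u_{I_0}(x)|+u_{I_*}(x)+2\sum_{\tau_0\le\tau\le\theta/2}\Lambda_\tau .
\end{equation}

Since $u(\cdot,x)\le1$, the square of the first term is at most
$$
Ck^{1/2}\int_\theta^{3\theta}\omega(u)\frac{2t}N|\partial_tu|^2\dd t .
$$
By Theorem \ref{energy}, the points where this term exceeds $\lambda_1/4$ for some $\theta$ have measure at most $Ck^{1/2}\|f\|_1$. By Lemma \ref{compare} $(ii)$ and (Q1), the points where the second term exceeds $\lambda_1/4$ have measure at most $C\|f\|_1$.

Call a scale $\tau$ in \eqref{chain} \emph{middle} if $H^8\le\nu(\tau)\le N/(8H^2)$, and \emph{outer} otherwise. It remains to treat the points where the sum of $\Lambda_\tau$ over one of these two classes exceeds $\lambda_1/8$.

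\textbf{Step 3.} The outer scales.

Let $v=u-\Phi(u)$. Then $u\ge v$ everywhere, and $u=v$ at $x$. Lemma \ref{compare} $(iii)$ with $s=s_*=\tau$ gives $u_{J+\tau}\ge P_\tau v_J-C\nu(\tau)^{-1/2}$ at $x$. Therefore
$$
\Lambda_\tau\le e_{\theta,\tau}(x)+C\nu(\tau)^{-1/2},\qquad e_{\theta,\tau}^2:=\frac1\tau\int_\theta^{3\theta}|v-P_\tau v|^2\dd t .
$$
The error terms add up to at most $Ck^{-1/4}$, which is less than $\lambda_1/16$ for large $d$. By \eqref{planch} and Theorem \ref{energy}, $\sum_{\theta,\tau}\|e_{\theta,\tau}\|_2^2\le C\|f\|_1$. There are at most $C\log k$ outer scales for each $\theta$. By the Cauchy--Schwarz and Chebyshev inequalities, they account for a set of measure at most $C\log k\,\|f\|_1$.

\textbf{Step 4.} The middle scales.

Divide the middle scales into the groups
$$
H^{8(3/2)^i}\le\nu(\tau)<H^{8(3/2)^{i+1}},\qquad i=0,1,\dots .
$$
At most $C\log k$ groups are nonempty. Fix one of them, $\cT$, with smallest element $\tau_-$ and largest element $\tau_+$. Put $T:=H\tau_+$ and $\ell:=HT\le\theta/8$. The ratios $T/\theta$ and $\ell/\theta$ do not depend on $\theta$.

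For $t_0\in T\mathbb Z\cap[\theta-2T,2\theta]$ and $z\in[\ell,\ell+T]$, consider the heat flow
$$
U(s):=P_{s+z}\,u(t_0-z).
$$
By Lemma \ref{compare} $(iii)$, it satisfies the assumptions of Theorem \ref{heat}. Denote its quantity $\delta$ by $\delta(\theta,t_0,z)$. Substituting $r=s+z$, we find
$$
\frac1T\int_\ell^{\ell+T}\sum_{t_0}\delta(\theta,t_0,z)\dd z\le\int_{\ell-T}^\infty e^{3-(r-\ell)/T}\int_{\theta/2}^{2\theta}\cI(P_ru^\theta(t'))\dd t'\,\frac{\mathrm dr}T .
$$
Put $r=\sigma\theta$, sum over $\theta$, and apply Theorem \ref{energy} for each $\sigma$. It follows that we can choose $z=z(\theta)$, independently of $x$, so that
\begin{equation}\label{sumdelta}
\sum_{\theta,t_0}\delta(\theta,t_0,z(\theta))\le C\|f\|_1 .
\end{equation}

For the time $t$ of Step 2, let $t_0$ be the largest multiple of $T$ not exceeding $t-\tau_+$. Then $[t-\tau,t+3\tau]\subset[t_0,t_0+2T]$ for all $\tau\in\cT$. Apply Lemma \ref{compare} $(iii)$ with first variable $t_0-z$ and $s_*=2\ell$. Since $\nu(\tau_+)\le\nu(\tau_-)^{3/2}$ and $\nu(\tau_-)\ge H^8$, we obtain
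$$
\sum_{\tau\in\cT}\Lambda_\tau-\sum_{\tau\in\cT}D_\tau(x)\le\frac{C}{\tau_-}\sqrt{\frac{\ell\theta}N}=\frac{CH\nu(\tau_+)^{1/2}}{\nu(\tau_-)}\le\frac CH .
$$

Suppose that the sum over the middle scales exceeds $\lambda_1/8$. Then $\sum_{\tau\in\cT}D_\tau(x)>c/\log k$ for some group $\cT$ and some $\theta$ and $t_0$. By Theorem \ref{heat} and \eqref{sumdelta}, each group accounts for a set of measure at most $Ck^{9/10}(\log k)^5\|f\|_1$. Summing over the groups proves \eqref{goal}.
\end{proof}

\section{Proof of Theorems \ref{energy} and \ref{heat}}\label{secproof}

\subsection{Energy estimate for the Darboux equation}

\begin{proof}[Proof of Theorem \ref{energy}]
Fix $\theta$. We have $u=A_tF$ with $F=P_{\sigma\theta}R_hf$. Hence $u$ solves \eqref{epd}, and $\int u\dd x=\|f\|_1$. In this proof we write $u_t$ for $\partial_tu$.

\textbf{Step 1.} The effect of the translation.

We claim that
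\begin{equation}\label{q}
-1\le q:=\frac{2t}N\frac{u_t}u\le\frac1{24}\qquad(0<t\le8\theta).
\end{equation}
The lower bound holds because $t^{d/2}u$ is nondecreasing in $t$. For the upper bound, note that $F-h\Delta F=P_{\sigma\theta}f\ge0$, so that $\Delta u\le u/h$. With $y=u_t/u$, equation \eqref{epd} gives
$$
y+\frac{2t}N(y_t+y^2)\le\frac1h .
$$
Hence $(t^{N/2}y)_t\le\frac N2t^{N/2-1}/h$. Integrating from $0$ gives $y\le1/h$, which proves \eqref{q}.

The mean of $F$ over the sphere of radius $r=\sqrt{2Nt}$ equals $u+\frac{2t}du_t\le2u$. The divergence theorem therefore gives $|\nabla u|\le2du/r$. Put
$$
\cI:=\cI(u(t)),\qquad\cJ:=\int\omega(u)\frac{2t}Nu_t^2\dd x,\qquad K:=\cI+\cJ .
$$
Since $\omega(u)u^2\le u$, we obtain the crude bound
\begin{equation}\label{crude}
K(t)\le CNt^{-1}\|f\|_1\qquad(0<t\le8\theta).
\end{equation}

\textbf{Step 2.} A differential inequality.

Let $\Psi''=\omega$ with $\Psi(0)=\Psi'(0)=0$. Then $0\le\Psi(u)\le2u$. Put $E(t):=\int\Psi(u)\dd x$. By \eqref{epd},
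\begin{equation}\label{entropy}
E'+\frac{2t}NE''=\cJ-\cI .
\end{equation}
Next, differentiate $K$, integrate by parts in $x$, and use \eqref{epd}. This gives
$$
K'=\int\omega'(u)u_t\Big(\frac{2t}Nu_t^2-|\nabla u|^2\Big)\dd x-2\Big(1-\frac1N\Big)\int\omega(u)u_t^2\dd x .
$$
Let $\rho:=-u\omega'(u)/\omega(u)\in[0,3/2]$. By \eqref{q} and $N\ge8$,
$$
\frac tNK'=\int\frac{\rho q}2\,\omega(u)\Big(|\nabla u|^2-\frac{2t}Nu_t^2\Big)\dd x-\Big(1-\frac1N\Big)\cJ\le\frac1{32}\cI-\frac18\cJ .
$$
Thus $3\cJ-\cI\le-\frac{24t}NK'$. Since $K=2(\cI-\cJ)+(3\cJ-\cI)$, identity \eqref{entropy} yields
\begin{equation}\label{diff}
K+\frac{24t}NK'\le-2\Big(E'+\frac{2t}NE''\Big)\qquad(0<t\le8\theta).
\end{equation}

\textbf{Step 3.} Summation over $\theta$.

Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $[0,1/4]$ and $\eta=1$ on $[1/2,\infty)$. Put $\chi(t):=\eta(t/\theta)-\eta(t/(16\theta))$. Then $\chi\ge0$, $\chi=1$ on $[\theta/2,4\theta]$, and $\chi$ is supported in $[\theta/4,8\theta]$. Multiplying \eqref{diff} by $\chi$ and integrating, we get
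$$
\int\Big(\chi-\frac{24}N(t\chi)'\Big)K\dd t\le2\int\chi'E\dd t+\frac CN\|f\|_1 .
$$
As $\chi$ is smooth and nonnegative, $|(t\chi)'|\le C\sqrt\chi$. Hence $\frac{24}N|(t\chi)'|\le\frac12\chi+CN^{-2}$ on the support of $\chi$. Using \eqref{crude} and displaying the dependence on $\theta$, we obtain
$$
\int_{\theta/2}^{3\theta}K_\theta\dd t\le4\int\partial_t\big[\eta(t/\theta)-\eta(t/(16\theta))\big]E_\theta(t)\dd t+\frac CN\|f\|_1 .
$$

By \eqref{incr}, the datum $F$ for $\theta$ is a random translate of the datum for $\theta/16$. Jensen's inequality gives $E_\theta\le E_{\theta/16}$. So the positive term for $\theta$ is at most the absolute value of the negative term for $\theta/16$. Only four positive terms are left unpaired, and each is at most $8\|f\|_1$. Finally, there are at most $C\log d$ values of $\theta$, so the errors add up to at most $C\|f\|_1$.
\end{proof}

\subsection{Two Gaussian estimates}

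Let $\mu_y=\mu_{y,\tau}$ be the law of $y+W_{\tau/2}$. It is the Gaussian measure with mean $y$ and covariance $\tau I$.

\begin{lemma}\label{PL}
Let $0<\alpha<1$, and let $E_1,E_2,Q$ be Borel sets. Suppose that $\alpha x_1+(1-\alpha)x_2\in Q$ whenever $x_i\in E_i$ and $|x_1-x_2|^2\le k\tau$. Then
$$
\mu_y(E_1)^\alpha\mu_y(E_2)^{1-\alpha}\le\mu_y(Q)+e^{-\alpha(1-\alpha)k/2}.
$$
\end{lemma}

\begin{proof}
Let $g$ be the density of $\mu_y$. Then
$$
g(x_1)^\alpha g(x_2)^{1-\alpha}=g(\alpha x_1+(1-\alpha)x_2)\,e^{-\alpha(1-\alpha)|x_1-x_2|^2/(2\tau)} .
$$
Apply (Q4) with $h_i=\mathbf 1_{E_i}g$ and $h_0=(\mathbf 1_Q+e^{-\alpha(1-\alpha)k/2})g$.
\end{proof}

\begin{lemma}\label{osc}
Let $0\le g\in L_1$ and $\gamma>0$, and let $L\ge1$ be dyadic. Put $\Gamma_\tau:=\min(\bar P_{L\tau}g,\gamma)$. Then
$$
\sum_{\tau\ \mathrm{dyadic}}\int\operatorname{Var}_{\mu_{y,\tau}}(\Gamma_\tau)\dd y\le4\gamma\|g\|_1 .
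$$
\end{lemma}

\begin{proof}
Let $\Theta(r)=r^2$ for $r\le\gamma$, and $\Theta(r)=2\gamma r-\gamma^2$ for $r>\gamma$. For $r,m\ge0$,
$$
\Theta(r)-\Theta(m)-\Theta'(m)(r-m)\ge(\min(r,\gamma)-\min(m,\gamma))^2 .
$$
Hence $\E\Theta(X)-\Theta(\E X)\ge\operatorname{Var}\min(X,\gamma)$ for every integrable random variable $X\ge0$.

Put $a=L\tau$. We have $\bar P_{2a}=\frac12(I+P_a)\bar P_a$, and $\frac12(I+P_a)$ is a random translation. It follows that
$$
\int\big(\Theta(\bar P_ag)-\Theta(\bar P_{2a}g)\big)\dd x\ge\frac14\int\E|\Gamma_\tau(x+W_a)-\Gamma_\tau(x)|^2\dd x .
$$
By Plancherel's theorem, the right side does not increase when $W_a$ is replaced by $W_\tau$. It then equals $\frac12\int\operatorname{Var}_{\mu_{y,\tau}}(\Gamma_\tau)\dd y$. The left sides telescope, and $0\le\int\Theta(\bar P_ag)\dd x\le2\gamma\|g\|_1$.
\end{proof}

\subsection{Estimate for the heat flow}\label{secheat}

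\begin{proof}[Proof of Theorem \ref{heat}]
We first define $\Omega^*$. Put $\eta_\tau(y):=\mu_{y,\tau}(\Omega)=P_{\tau/2}\mathbf 1_\Omega(y)$ and
$$
V(x):=\sum_{\tau\text{ dyadic}}\operatorname{Var}_{\mu_{x,\tau}}(\eta_\tau).
$$
Then $\int V\dd x=\sum_\tau(\|P_{\tau/2}\mathbf 1_\Omega\|_2^2-\|P_\tau\mathbf 1_\Omega\|_2^2)\le|\Omega|$. Let
$$
\Omega^*:=\Omega\cup\Big\{\sup_sP_s\mathbf 1_\Omega>\frac1{40}\Big\}\cup\Big\{V>\frac1{1600}\Big\}.
$$
By (Q2), $|\Omega^*|\le C_1|\Omega|$. By Chebyshev's inequality,
\begin{equation}\label{clump}
\sum_{\tau\text{ dyadic}}\mu_{x,\tau}\{\eta_\tau>1/20\}\le1\qquad(x\notin\Omega^*).
\end{equation}

Let $L$ be the dyadic number in $[k^{1/10},2k^{1/10})$, and put
$$
\gamma:=k^{-4/5},\qquad\varepsilon:=\frac{\lambda}{160k},\qquad\beta:=\frac{\varepsilon^2}{80\gamma}\ge ck^{-11/5}.
$$
For large $k$ we have $\gamma\le\lambda/4$ and $\beta\le\min(\varepsilon,\gamma/8)$. Also, $k/H$ and $L/H$ are as small as we wish compared with $\beta$.

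\textbf{Step 1.} Decomposition into almost convex pieces.

Put $w:=\Phi(U)$, $v:=U-w$ and $\chi(s):=e^{2-s/T}$. Then $\partial_sw=\Delta w-S$, where $S:=\Phi''(U)|\nabla U|^2\ge0$. By \eqref{trunc},
$$
G_0:=\int_{-T}^\infty\chi(s)S(s)\dd s\quad\text{satisfies}\quad\|G_0\|_1\le C\delta .
$$

Fix $\tau\in\cT$ and put $a:=L\tau\le T$. For $s\ge-T$ let $b(s):=\min(a,s+T)$, and define
$$
F(s):=P_{b(s)}w(s-b(s)),\qquad G:=\frac1\tau\int_{-T}^\infty\chi(s)F(s)\dd s,\qquad\Gamma:=\min(L\bar P_aG_0,\gamma).
$$
From now on, $I$ denotes a dyadic interval of length $\tau$ in $[0,2T]$. Since $\chi\ge1$ on $[0,2T]$, we have $\sum_IF_I\le G$. Moreover,
\begin{equation}\label{split}
U_I=P_av_{I-a}+F_I .
\end{equation}

Duhamel's formula gives $F(s)=w(s)+\int_0^{b(s)}P_rS(s-r)\dd r$. Consequently,
$$
G=\frac1\tau\int_{-T}^\infty\chi(s)w(s)\dd s+\frac1\tau\int_0^ae^{-r/T}P_rG_0\dd r .
$$
The first term is nonnegative and vanishes outside $\Omega$. Also $\gamma a/T\le\beta$. Hence
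\begin{equation}\label{G}
G\ge\Gamma-\beta\ \text{ everywhere},\qquad G\le\Gamma\ \text{ on }\Omega^c\cap\{\Gamma<\gamma\}.
\end{equation}

We now record the convexity. Let $0<\alpha<1$, $|x_1-x_2|^2\le k\tau$ and $x_0=\alpha x_1+(1-\alpha)x_2$. The function $\log P_r\phi(x)+|x|^2/(4r)$ is convex, because up to a constant it is the logarithm of a Laplace transform. For $s\ge-T$ we have $s+z\ge HT/2$, and so
\begin{equation}\label{logconv}
U(s,x_0)\le e^\kappa\,U(s,x_1)^\alpha U(s,x_2)^{1-\alpha},\qquad\kappa:=\frac{k\tau}{8HT}.
\end{equation}
Note that $\sqrt{\Phi(e^r)}=2\sinh(r_+/2)$ is convex and nondecreasing in $r$. Also $\Phi(u)\le\Phi(e^{-\kappa}u)+\kappa u$. Therefore
$$
w(x_0)\le\kappa U(x_0)+\big(\alpha\sqrt{w(x_1)}+(1-\alpha)\sqrt{w(x_2)}\big)^2 .
$$
This holds for every common translate of the three points. By Minkowski's inequality, for every bounded weight $m\ge0$ that is integrable on $[-T,\infty)$, the function $F^m:=\int mF\dd s$ satisfies
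\begin{equation}\label{three}
F^m(x_0)\le\kappa\int m(s)U(s,x_0)\dd s+\big(\alpha\sqrt{F^m(x_1)}+(1-\alpha)\sqrt{F^m(x_2)}\big)^2 .
\end{equation}

\textbf{Step 2.} If the sum is nearly constant, then so are the pieces.

For $y\in\R^d$ write $\mu=\mu_{y,\tau}$, and define
$$
g(y):=\int\Gamma\dd\mu,\quad Q_y:=\{|\Gamma-g(y)|>\beta\},\quad p(y):=\mu(Q_y),\quad\cG_y:=(\Omega\cup Q_y)^c .
$$
Call $y$ \emph{quiet} if
$$
\eta_\tau(y)\le1/20,\qquad p(y)\le1/20,\qquad\varepsilon\le g(y)\le3\gamma/4 .
$$
Let $y$ be quiet, and put $p':=p(y)+e^{-k/8}$. Then $\mu(\cG_y)\ge0.9$. By \eqref{G}, $G\le g(y)+\beta\le\gamma$ on $\cG_y$.

Let $\cA$ be any family of the intervals $I$, and put $F_\cA:=\sum_{I\in\cA}F_I$. Suppose that $x_1,x_2\in\cG_y$ satisfy $|x_1-x_2|^2\le k\tau$ and $|F_\cA(x_1)-F_\cA(x_2)|\ge\varepsilon$. Let $x_0$ be their midpoint. By \eqref{logconv}, $U(s,x_0)\le e^\kappa$ for all $s\ge-T$. Both $F_\cA$ and $G-F_\cA$ have the form $F^m$ with $m\ge0$. Adding the two inequalities \eqref{three}, we get
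\begin{align*}
G(x_0)&\le\frac{Ck}H+\frac{G(x_1)+G(x_2)}2-\frac14\big(\sqrt{F_\cA(x_1)}-\sqrt{F_\cA(x_2)}\big)^2\\
&\le\beta+g(y)+\beta-\frac{\varepsilon^2}{16\gamma}=g(y)-3\beta .
\end{align*}
By \eqref{G}, this forces $x_0\in Q_y$.

Let $m_\cA$ be a median of $F_\cA$ under the restriction of $\mu$ to $\cG_y$. Apply Lemma \ref{PL} with $\alpha=1/2$ to the sets
$$
E_1=\cG_y\cap\{F_\cA\ge m_\cA+\varepsilon\},\qquad E_2=\cG_y\cap\{F_\cA\le m_\cA\}.
$$
Since $\mu(E_2)\ge0.45$, we get $\mu(E_1)\le3p'$. The same bound holds for $\cG_y\cap\{F_\cA\le m_\cA-\varepsilon\}$. Thus the pairs $(x,x')\in\cG_y^2$ with $|F_\cA(x)-F_\cA(x')|\ge2\varepsilon$ have $\mu\otimes\mu$-measure at most $12p'$.

Now choose $\cA$ uniformly at random. If $|F_I(x)-F_I(x')|\ge4\varepsilon$ for some $I$, then $|F_\cA(x)-F_\cA(x')|\ge2\varepsilon$ with probability at least $1/2$. Hence
$$
\mu\otimes\mu\big\{(x,x')\in\cG_y^2:\max_I|F_I(x)-F_I(x')|\ge4\varepsilon\big\}\le24p' .
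$$
Call $x\in\cG_y$ \emph{typical for $y$} if
$$
\mu\big\{x'\in\cG_y:\max_I|F_I(x)-F_I(x')|<4\varepsilon\big\}\ge0.8 .
$$
By Markov's inequality,
\begin{equation}\label{atyp}
\mu\{x\in\cG_y:x\text{ is not typical for }y\}\le240p' .
\end{equation}

\textbf{Step 3.} Lower deviations.

We claim that if $y$ is quiet and $x$ is typical for $y$, then
\begin{equation}\label{lower}
F_I(x)-\int F_I\dd\mu_y\le40\varepsilon\quad\text{for every }I .
\end{equation}
Fix $I$. For $2\le r\le k/12$, put $\alpha=1/r$ and
$$
E_1:=\{F_I\le F_I(x)-12\varepsilon r\},\qquad E_2:=\cG_y\cap\{|F_I-F_I(x)|<4\varepsilon\}.
$$
Let $x_i\in E_i$, $|x_1-x_2|^2\le k\tau$ and $x_0=\alpha x_1+(1-\alpha)x_2$. If $x_0$ belonged to $E_2$, then $U(\cdot,x_0)\le1$. Then \eqref{three} would give
$$
F_I(x_0)\le\kappa+\alpha F_I(x_1)+(1-\alpha)F_I(x_2)\le F_I(x)-7\varepsilon,
$$
which is a contradiction. So $x_0\in E_2^c$.

Lemma \ref{PL} now gives $0.8\,\mu_y(E_1)^{1/r}\le0.2+e^{-3}\le0.25$. Hence $\mu_y(E_1)\le e^{-r}$. Since $F_I\ge0$ and $F_I(x)\le\gamma$,
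$$
\int(F_I(x)-F_I)_+\dd\mu_y\le24\varepsilon+12\varepsilon\int_2^\infty e^{-r}\dd r+\gamma e^{-k/12}\le40\varepsilon .
$$
This proves \eqref{lower}.

\textbf{Step 4.} Summation over the scales.

By (Q1), the set $X_0:=\{L\cM G_0>\gamma/2\}$ has measure at most $CL\delta/\gamma\le Ck^{9/10}\delta$. Let $x\notin\Omega^*\cup X_0$. By \eqref{G}, $F_I(x)\le G(x)\le\Gamma(x)\le\gamma/2$.

Let $b_\tau(x)$ be the $\mu_{x,\tau}$-measure of the set of $y$ for which at least one of the following holds:
\begin{itemize}
\item $p(y)>1/20$;
\item $x\in Q_y$;
\item $y$ is quiet and $x\in\cG_y$, but $x$ is not typical for $y$.
\end{itemize}
We claim that
\begin{equation}\label{recent}
F_I(x)-P_\tau F_I(x)\le40\varepsilon+\gamma\mu_{x,\tau}\{\eta_\tau>1/20\}+\gamma b_\tau(x).
\end{equation}
We may assume that $F_I(x)>40\varepsilon$. Then $40\varepsilon\le\Gamma(x)\le\gamma/2$, so $x\notin Q_y$ implies $\varepsilon\le g(y)\le3\gamma/4$. Consequently, if $\eta_\tau(y)\le1/20$ and none of the three conditions holds, then $y$ is quiet and $x$ is typical for $y$. Since
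$$
P_\tau F_I(x)=\iint F_I\dd\mu_y\,\mu_{x,\tau}(\mathrm dy),
$$
the claim follows from \eqref{lower}.

The Gaussian kernel is symmetric, and $|\{g\ge\varepsilon\}|\le\|\Gamma\|_1/\varepsilon\le CL\delta/\varepsilon$. Hence Fubini's theorem and \eqref{atyp} give
$$
\int b_\tau\dd x\le261\int p(y)\dd y+Ce^{-k/8}L\delta/\varepsilon .
$$
By Chebyshev's inequality, $p(y)\le\beta^{-2}\operatorname{Var}_{\mu_y}(\Gamma)$. Applying Lemma \ref{osc} to $LG_0$, we obtain
\begin{equation}\label{bsum}
\gamma\sum_{\tau\in\cT}\int b_\tau\dd x\le\frac{C\gamma^2L\delta}{\beta^2}+C\delta\le\frac{C\gamma^4L\delta}{\varepsilon^4}+C\delta\le C\lambda^{-4}k^{9/10}\delta .
\end{equation}

It remains to treat the first term in \eqref{split}. Put $o_\tau:=\max_I|(I-P_\tau)P_{L\tau}v_{I-L\tau}|$, where the first $I$ is the identity operator. By \eqref{planch},
\begin{equation}\label{old}
\sum_{\tau\in\cT}\|o_\tau\|_2^2\le\frac CL\int_{-T}^{2T}\cI(U(s))\dd s\le\frac{C\delta}L .
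\end{equation}

We have $U_{I+\tau}=P_\tau U_I$. Combining \eqref{split}, \eqref{recent} and \eqref{clump}, we get, for $x\notin\Omega^*\cup X_0$,
$$
\sum_{\tau\in\cT}D_\tau\le\sum_{\tau\in\cT}o_\tau+40k\varepsilon+\gamma+\gamma\sum_{\tau\in\cT}b_\tau\le\frac\lambda2+\sum_{\tau\in\cT}o_\tau+\gamma\sum_{\tau\in\cT}b_\tau .
$$
By \eqref{old} and the Cauchy--Schwarz inequality, $\sum o_\tau>\lambda/4$ on a set of measure at most $C\lambda^{-2}k\delta/L$. By \eqref{bsum}, $\gamma\sum b_\tau>\lambda/4$ on a set of measure at most $C\lambda^{-5}k^{9/10}\delta$. Since $k/L\le k^{9/10}$, the proof is complete.
\end{proof}

\section{Applications}\label{secapp}

We give two consequences of Theorem \ref{main}. The first concerns subordinate Brownian motions, and it includes the heat semigroup. No scaling condition is imposed on the subordinator.

\begin{theorem}
Let $d\ge2$, and let $S$ be any subordinator independent of $W$. Then, for $f\in L_1(\R^d)$ and $\lambda>0$,
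$$
\Big|\Big\{x:\sup_{t>0}\E|f(x+W_{S_t})|>\lambda\Big\}\Big|\le C(\log d)^{11/12}\lambda^{-1}\|f\|_1 ,
$$
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
By \eqref{bessel} with $t=0$, we have $P_s|f|\le Mf$ for all $s>0$. Also $|f|\le Mf$ almost everywhere. Conditioning on $S_t$ shows that the supremum is at most $Mf$ almost everywhere. Now apply Theorem \ref{main}.
\end{proof}

The second consequence concerns $p$ near $1$. It replaces the factor $\sqrt d$ in the bound $C\sqrt d\,p/(p-1)$ of \cite{SS} by a power of $\log d$.

\begin{theorem}
For $d\ge2$ and $1<p<\infty$,
$$
\|Mf\|_p\le C\Big(\frac p{p-1}(\log d)^{11/12}\Big)^{1/p}\|f\|_p .
$$
\end{theorem}

\begin{proof}
Splitting $f$ at height $\lambda/2$ gives
$$
|\{Mf>\lambda\}|\le2\cC_d\lambda^{-1}\int_{\{|f|>\lambda/2\}}|f|\dd x .
$$
Multiply by $p\lambda^{p-1}$ and integrate in $\lambda$. This yields $\|Mf\|_p^p\le2^p\frac p{p-1}\cC_d\|f\|_p^p$, and Theorem \ref{main} finishes the proof.
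\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} J. M. Aldaz, \emph{The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension}, Ann. of Math. 173 (2011).
\bibitem{BG} L. Boccardo, T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
\bibitem{CKP} J.-H. Choi, J. Kang, D. Park, \emph{A regularity theory for parabolic equations with anisotropic non-local operators in $L_q(L_p)$ spaces}, arXiv preprint, 2023.
\bibitem{DS} N. Dunford, J. T. Schwartz, \emph{Linear Operators, Part I}, Interscience, 1958.
\bibitem{EL} R. Eldan, J. R. Lee, \emph{Regularization under diffusion and anticoncentration of the information content}, Duke Math. J. 167 (2018).
\bibitem{Ga} R. J. Gardner, \emph{The Brunn--Minkowski inequality}, Bull. Amer. Math. Soc. 39 (2002).
\bibitem{IS} A. S. Iakovlev, J.-O. Str\"omberg, \emph{Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes in high dimensions}, Math. Res. Lett. 20 (2013).
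\bibitem{KP} N. V. Krylov, E. Priola, \emph{Poisson stochastic process and basic Schauder and Sobolev estimates in the theory of parabolic equations}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{Ma} B. Maurey, \emph{Some deviation inequalities}, Geom. Funct. Anal. 1 (1991).
\bibitem{Me} A. D. Melas, \emph{The best constant for the centered Hardy--Littlewood maximal inequality}, Ann. of Math. 157 (2003).
\bibitem{MS} M. T. Men\'arguez, F. Soria, \emph{On the maximal operator associated to a convex body in $\R^n$}, Collect. Math. 43 (1992).
\bibitem{NT} A. Naor, T. Tao, \emph{Random martingales and localization of maximal inequalities}, J. Funct. Anal. 259 (2010).
\bibitem{Or} D. Ornstein, \emph{On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. 18 (1968/69).
\bibitem{PV} G. Paouris, P. Valettas, \emph{A Gaussian small deviation inequality for convex functions}, Ann. Probab. 46 (2018).
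\bibitem{SpS} D. Spector, C. B. Stockdale, preprint on the weak type $(1,1)$ bound for the Hardy--Littlewood maximal function, 2026.
\bibitem{St70} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.
\bibitem{St82} E. M. Stein, \emph{The development of square functions in the work of A. Zygmund}, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{SS} E. M. Stein, J.-O. Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983).
\bibitem{Ta} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015).
\end{thebibliography}

\end{document}
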